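# A Gordon theorem for sparse random matrices, and the Plan–Vershynin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a sparse random sign matrix distorts an arbitrary subset of the sphere by at most a constant times one width of that set, plus a term that is negligible at polylogarithmic sparsity. At constant distortion the resulting criterion is also necessary, for every set, up to constant factors in the number of rows and the sparsity. This removes the logarithmic losses in embedding dimension from the theory of Bourgain, Dirksen and Nelson. The main tool is a two-sided Chevet inequality for matrices with arbitrary i.i.d. centered entries. We also prove the conjecture of Plan and Vershynin on matrices with independent subgaussian columns of random length.

## 1. Results

Throughout, $N=m+n$, $\|\cdot\|$ is the Euclidean norm, and $C$, $c$ and the constants implied by $\lesssim$ are absolute. For bounded $T\subset\mathbb R^n$ put
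$$h(y)=\sup_{x\in T}|\langle y,x\rangle|,\qquad \gamma(T)=\mathbb E\,h(g),\qquad \operatorname{rad}(T)=\sup_{x\in T}\|x\|,$$
where $g$ is standard Gaussian. The distortion of an $m\times n$ matrix $\Phi$ on $T\subset S^{n-1}$ is
$$\delta_T(\Phi)=\sup_{x\in T}\big|\|\Phi x\|-1\big|.$$

Gordon's theorem [G] gives $\mathbb E\delta_T\lesssim\gamma(T)/\sqrt m$ for a normalized Gaussian matrix. We seek its counterpart for the standard sparse models. Let $1\le s\le m$ be integers. The columns are independent, the nonzero entries are $\pm s^{-1/2}$ with independent uniform signs, and the support of a column is chosen in one of three ways:

- **(a)** each position is included independently with probability $s/m$;
- **(b)** the support is a uniform $s$-subset;
- **(c)** the rows form $s$ equal blocks, and one uniform position is chosen in each (SparseStack).

### Previous results

For arbitrary $T$, the main result is due to Bourgain, Dirksen and Nelson [BDN]. They obtain distortion $\varepsilon$ when
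$$m\gtrsim\frac{(\log m)^3(\log n)^5\gamma(T)^2}{\varepsilon^2},\qquad s\gtrsim\frac{(\log m)^6(\log n)^4}{\varepsilon^2},\qquad (\log m)^2(\log n)^{5/2}\kappa'(T)<\varepsilon,$$
where $\kappa'$ is a sparsified Gaussian width. They leave sharp parameters to future work.

Plan and Vershynin [PV] prove $\mathbb E\delta_T\lesssim\gamma(T)/\sqrt{s\log(2m/s)}$ in model (b). This has no ambient logarithms, but it needs $s$ nearly as large as $\gamma(T)^2$.

The optimal number of rows is known to suffice for finite sets [KN] and for a single subspace [CDDR]. For subspaces, the Nelson–Nguyen conjecture was recently proved in [SS]. These subspace proofs are spectral. A geometric approach to subspaces [Ti] loses a $(\log\log)^2$ factor in the dimension.

### The sparse Gordon theorem

With $A$ drawn from model (a), define
$$\kappa=\kappa_{m,s}(T)=\sup_{\|u\|\le1}\ \mathbb E\sup_{x\in T}|\langle u,Ax\rangle|=\sup_{\|u\|\le 1}\mathbb E\,h(A^{\mathsf T}u).$$
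Here $u$ is deterministic, so $A^{\mathsf T}u$ has i.i.d. coordinates. For a Gaussian matrix the same expression equals $\gamma(T)/\sqrt m$.

**Theorem 1.** In each of the three models, for every $T\subset S^{n-1}$ and $q\ge1$,
$$\|\delta_T(\Phi)\|_{L_q}\lesssim \kappa_{m,s}(T)+\frac{\log N+\sqrt q}{\sqrt s}.$$

The converse holds for each individual set.

**Theorem 2.** Let $T\subset S^{n-1}$, $s\ge\log^2N$ and $L\ge1$. Suppose that in model (a) or (b), $\sup_{x\in T}\|\Phi x\|\le L$ with probability at least $1/2$. Then $\kappa_{rm,rs}(T)\lesssim L/\sqrt r$ for every integer $r\ge1$. Consequently, if $rm\le n$, each model with parameters $(rm,rs)$ has $\mathbb E\delta_T\lesssim L/\sqrt r$.

Thus, for $s\ge\log^2N$, the width $\kappa$ determines up to constant factors which pairs $(m,s)$ embed a given set with constant distortion.

**Corollary 3.** Let $0<\varepsilon<1$. For the following sets, $\mathbb E\delta_T\le\varepsilon$ whenever $m\ge C\varepsilon^{-2}m_0$ and $m\ge s\ge C\varepsilon^{-2}(\log^2N+s_0)$.

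| | Unit vectors forming $T$ | $m_0$ | $s_0$ |
|---|---|---|---|
| (i) | those in a union of $M$ subspaces of dimension $d$, with $\alpha=\sup_T\lVert x\rVert_\infty$ | $d+\log M$ | $\min(\log M,\alpha^2\log^2M)$ |
| (ii) | $\Psi z$ with $\lVert z\rVert_1\le\sqrt k$, where $k\le n$ and $\Psi$ is orthogonal with entries bounded by $\mu/\sqrt n$ | $k\log(en/k)$ | $\mu^2$ |
| (iii) | $d\times d$ matrices of nuclear norm at most $\sqrt r$ | $rd$ | $r\log d$ |

In each case $m_0$ is the usual bound for a dense Gaussian matrix. Preconditioning in the spirit of Ailon and Chazelle [AC] gives the Gaussian bound for every set.

**Corollary 4.** Let $\mathsf H$ be the orthogonal Walsh–Hadamard matrix. Let $\Pi$ be a uniform permutation matrix and $\Sigma$ a diagonal matrix of random signs, with $\Phi,\Pi,\Sigma$ independent. For every $T\subset S^{n-1}$,
$$\mathbb E\,\delta_T(\Phi\mathsf H\Pi\Sigma)\lesssim\frac{\gamma(T)}{\sqrt m}+\frac{\log N}{\sqrt s}.$$

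For $m\le n$, this gives distortion $\varepsilon$ with $m=O(\varepsilon^{-2}(\gamma(T)^2+\log^2n))$, in time $O(\varepsilon^{-2}n\log^2n)$.

### Chevet's inequality for arbitrary i.i.d. entries

For bounded $U\subset\mathbb R^m$ and $T\subset\mathbb R^n$, put
$$w_A(U,T)=\sup_{u\in U}\mathbb E\sup_{x\in T}|\langle u,Ax\rangle|+\sup_{x\in T}\mathbb E\sup_{u\in U}|\langle u,Ax\rangle|.$$

**Theorem 5.** If $A$ has i.i.d. centered entries, then
$$\tfrac12w_A(U,T)\le\mathbb E\sup_{u\in U,x\in T}|\langle u,Ax\rangle|\lesssim w_A(U,T)+\operatorname{rad}(U)\operatorname{rad}(T)\,\log N\ \mathbb E\max_{i,j}|A_{ij}|.$$

For Gaussian entries this holds without the last term and is Chevet's inequality. Two-sided analogues were known for exponential and Weibull entries [ALLPT, LS].

### The Plan–Vershynin conjecture

**Theorem 6.** Let $A$ have independent centered columns with $\|A_j\|_{\psi_2}:=\sup_{\|u\|=1}\|\langle A_j,u\rangle\|_{\psi_2}\le K$. Let $D=\operatorname{diag}(\|A_j\|)$. For every bounded $T\subset\mathbb R^n$,
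$$\mathbb E\sup_{x\in T}\big|\|Ax\|-\|Dx\|\big|\lesssim K\gamma(T).$$

This was proved in [PV] when $D$ is a deterministic multiple of the identity, and conjectured there in general.

**What is not claimed.** Theorem 2 gives sharpness at constant distortion. The sparsity $\varepsilon^{-2}\log^2N$ is not always optimal: [KN] and [SS] have better dependence on $\varepsilon$, and none on $n$, for their particular sets.

## 2. Standard tools

**(F1) Contraction** [LT, Ch. 4]. If the $\xi_i$ are independent and symmetric, $F$ is convex and $|a_i|\le|b_i|$, then $\mathbb EF((a_i\xi_i)_i)\le\mathbb EF((b_i\xi_i)_i)$.

**(F2) Convex concentration** (Talagrand; see [V, Ch. 5]). If $F$ is a convex $L$-Lipschitz function of independent variables bounded by $K$, then $\|F-\mathbb EF\|_{L_q}\lesssim KL\sqrt q$. Hence $M$ such nonnegative functions satisfy
$$\|\max_lF_l\|_{L_q}\le\max_l\mathbb EF_l+CKL\sqrt{q+\log M}.$$

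**(F3) Decoupling** (the argument of [V, §6.1]). If $\Phi$ has independent centered columns and $\Phi'$ is an independent copy, then
$$\Big\|\sup_{x\in T}\Big|\sum_{i\ne j}x_ix_j\langle\Phi_i,\Phi_j\rangle\Big|\Big\|_{L_q}\le4\Big\|\sup_{x\in T}|\langle\Phi x,\Phi'x\rangle|\Big\|_{L_q}.$$

**(F4) Majorizing measures** [Ta]. There are nested partitions $\mathcal A_k$ of $T$, with $\mathcal A_0=\{T\}$ and $|\mathcal A_k|\le2^{2^k}$, such that $\sum_k2^{k/2}\operatorname{diam}\mathcal A_k(x)\lesssim\gamma(T)$ for all $x\in T$. Here $\mathcal A_k(x)$ is the cell containing $x$. If $Z_0=0$ and $\|Z_x-Z_y\|_{\psi_2}\le\|x-y\|$ on $T\cup\{0\}$, then $\|\sup_T|Z_x|\|_{L_q}\lesssim\gamma(T)+\sqrt q\operatorname{rad}(T)$.

**(F5) Tail comparison** [LT, Lemma 4.6]. Suppose $\xi$ and $\zeta$ have independent symmetric coordinates, $M\ge1$, and $\mathbb P(|\xi_j|>t)\le M\,\mathbb P(|\zeta_j|>t)$ for all $j$ and $t>0$. Then $\mathbb Eh(\xi)\le M\,\mathbb Eh(\zeta)$.

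## 3. The interpolation

We replace the entries of a Poissonized matrix by terms that depend only on $u$ or only on $x$. This type of interpolation comes from diluted spin glasses [FL]. To control its derivative we add a random perturbation that isolates the magnitude of each coordinate of the maximizer, in the spirit of the isolation lemma [MVV].

Let $\eta$ be a power of two in $[N^{-2}/2,N^{-2}]$. For $t\ne0$, the *level* $\lambda(t)$ is the least power of two that is at least $|t|$. Set $\lambda(0)=0$. Numbers in $\eta\mathbb Z\cap[-1,1]$ have $O(\log N)$ possible levels.

Let $\xi$ be symmetric with $|\xi|\le1$. Let $P_t$ be a matrix with independent entries, each a sum of a Poisson$(t)$ number of independent copies of $\xi$.

**Proposition 7.** Let $U$ and $T$ be subsets of Euclidean unit balls of dimension at most $N$, with coordinates in $\eta\mathbb Z$. Suppose there are vectors $a,b$ such that $(\lambda(u_i))_i$ is a permutation of $a$ for every $u\in U$, and $(\lambda(x_j))_j$ is a permutation of $b$ for every $x\in T$. Then
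$$\mathbb E\max_{u,x}\langle u,P_1x\rangle\le256\,\mathbb E\max_x\langle a,P_1x\rangle+256\,\mathbb E\max_u\langle u,P_1b\rangle+C\log N.$$

*Proof.* Take independent standard exponential variables $L_{i,\alpha}$ and $L'_{j,\beta}$, indexed by coordinates and levels. For $\sigma=(u,x)\in U\times T$, set
$$W(\sigma)=\sum_i\lambda(u_i)^2L_{i,\lambda(u_i)}+\sum_j\lambda(x_j)^2L'_{j,\lambda(x_j)}.$$
The coefficients sum to at most $8$. Thus $W\ge0$ and $\mathbb E\max W\lesssim\log N$. With all ingredients independent, define
$$H_t(\sigma)=\langle u,P_tx\rangle+256\langle a,P'_{1-t}x\rangle+256\langle u,P''_{1-t}b\rangle+W(\sigma).$$
It suffices to show that $\varphi(t)=\mathbb E\max H_t$ is nonincreasing on $[0,1]$.

**Step 1: the derivative.** Fix $t$ and write $H=H_t$. Break all ties by one fixed ordering of $U\times T$. Let $\sigma^*=(u^*,x^*)$ maximize $H$, and put $g(\sigma)=H(\sigma^*)-H(\sigma)\ge0$. For a function $f$ on $U\times T$, define
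$$\Psi(f)=\tfrac12\big(\max(H+f)+\max(H-f)\big)-\max H,\qquad \Omega(f)=\max_\sigma\big(|f(\sigma)-f(\sigma^*)|-g(\sigma)\big).$$
These are the average and the maximum of the two nonnegative numbers $\max_\sigma(\pm(f(\sigma)-f(\sigma^*))-g(\sigma))$. Hence $\Omega/2\le\Psi\le\Omega$.

For $\nu\sim\text{Poisson}(t)$ we have $\frac d{dt}\mathbb EF(\nu)=\mathbb E[F(\nu+1)-F(\nu)]$. So, with $z$ an independent copy of $|\xi|$,
$$\varphi'(t)=\sum_{i,j}\mathbb E\big[\Psi(zu_ix_j)-\Psi(256za_ix_j)-\Psi(256zb_ju_i)\big].$$

For $c\ge0$ let $X_j(c)=\Omega(cx_j)$ and $Y_i(c)=\Omega(cu_i)$. These functions are convex, nonnegative and zero at zero. They are therefore nondecreasing and superadditive. In particular, $\Psi(256cx_j)\ge\frac12X_j(256c)\ge X_j(128c)$, and likewise for $Y_i$. It remains to prove, for each fixed $z\in[0,1]$,
$$\mathbb E\sum_{i,j}\Omega(zu_ix_j)\le\mathbb E\sum_{i,j}\big[X_j(128za_i)+Y_i(128zb_j)\big].\tag{1}$$

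**Step 2: a deterministic bound.** Consider positive levels $\alpha$ for which $S_{i\alpha}=\{\sigma:\lambda(u_i)=\alpha\}$ is nonempty. Let $\sigma^{i\alpha}=(u^{i\alpha},x^{i\alpha})$ maximize $H$ on $S_{i\alpha}$, and put
$$g_{i\alpha}=g(\sigma^{i\alpha}),\qquad X_j^{i\alpha}(c)=\max_{\sigma\in S_{i\alpha}}\big(c|x_j-x_j^{i\alpha}|+H(\sigma)-H(\sigma^{i\alpha})\big).$$
Summing over these levels, define
$$R_{ij}=\sum_{\alpha\ge4\lambda(u_i^*)}\big(8z\alpha\lambda(x_j^{i\alpha})-g_{i\alpha}\big)_++\sum_\alpha X_j^{i\alpha}(8z\alpha)\,\mathbf 1\{g_{i\alpha}\le2\alpha^2\}.\tag{2}$$
Define $R'_{ij}$ in the same way with the roles of $u$ and $x$ exchanged. We claim that
$$\Omega(zu_ix_j)\le X_j(4z\lambda(u_i^*))+Y_i(4z\lambda(x_j^*))+R_{ij}+R'_{ij}.\tag{3}$$

Let $\sigma=(u,x)$ attain the left side, and put $\alpha=\lambda(u_i)$ and $\beta=\lambda(x_j)$. If $\alpha\le2\lambda(u_i^*)$, write $u_ix_j-u_i^*x_j^*=u_i(x_j-x_j^*)+x_j^*(u_i-u_i^*)$ to get
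$$|u_ix_j-u_i^*x_j^*|\le\max\big(4\lambda(u_i^*)|x_j-x_j^*|,\ 4\lambda(x_j^*)|u_i-u_i^*|\big).$$
This gives (3). The case $\beta\le2\lambda(x_j^*)$ is symmetric.

Otherwise $\alpha,\beta>0$, $\alpha\ge4\lambda(u_i^*)$ and $\beta\ge4\lambda(x_j^*)$. By symmetry assume $\alpha\ge\beta$. Then
$$0\le\Omega(zu_ix_j)\le2z\alpha\beta-g(\sigma),\qquad\text{so}\qquad g_{i\alpha}\le g(\sigma)\le2\alpha^2.$$
Since $|x_j|>\beta/2$, one of the following holds.

- $|x_j^{i\alpha}|\ge\beta/4$. Then $2z\alpha\beta-g(\sigma)\le8z\alpha\lambda(x_j^{i\alpha})-g_{i\alpha}$.
- $|x_j-x_j^{i\alpha}|\ge\beta/4$. Then $2z\alpha\beta-g(\sigma)\le X_j^{i\alpha}(8z\alpha)$, because $g(\sigma)\ge H(\sigma^{i\alpha})-H(\sigma)$.

This proves (3).

**Step 3: the first sum in (2).** The vector $x^{i\alpha}$ does not depend on $j$. After summing over $j$, we may therefore replace $\lambda(x_j^{i\alpha})$ by $b_j$. For each $j$,
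$$\sum_{\alpha\ge4\lambda(u_i^*)}(8z\alpha b_j-g_{i\alpha})_+\le Y_i(64zb_j).\tag{4}$$
Indeed, if the sum is nonzero, let $\alpha$ be the largest level with a positive term. Levels are geometric, so the sum is at most $16z\alpha b_j-g_{i\alpha}$. Also $|u_i^{i\alpha}-u_i^*|\ge\alpha/2-\alpha/4$. Testing $Y_i$ at $\sigma^{i\alpha}$ gives (4).

**Step 4: the second sum in (2).** Condition on everything except $L=L_{i,\alpha}$. This variable adds $\alpha^2L$ to $H$ on $S_{i\alpha}$ and has no effect elsewhere. So $\sigma^{i\alpha}$ and $X_j^{i\alpha}$ do not depend on $L$, and $g_{i\alpha}=\alpha^2(\tau-L)_+$ for some fixed $\tau\in[-\infty,\infty)$. Since $L$ is exponential,
$$\mathbb P(g_{i\alpha}\le2\alpha^2)=\mathbb P(L\ge\tau-2)\le e^2\,\mathbb P(L>\tau).$$
When $L>\tau$ we have $\sigma^*=\sigma^{i\alpha}$. In that case $\lambda(u_i^*)=\alpha$ and $X_j^{i\alpha}\le X_j$. Removing the conditioning and summing over $\alpha$ gives
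$$\mathbb E\sum_\alpha X_j^{i\alpha}(8z\alpha)\mathbf 1\{g_{i\alpha}\le2\alpha^2\}\le e^2\,\mathbb EX_j(8z\lambda(u_i^*)).\tag{5}$$

Now sum (3) over $i,j$, using (4), (5) and their counterparts for $R'$. The levels of $u^*$ and $x^*$ are permutations of $a$ and $b$. So the left side of (1) is at most
$$\mathbb E\sum_{i,j}\big[X_j(4za_i)+e^2X_j(8za_i)+X_j(64za_i)\big]$$
plus the same expression in $Y_i$ and $b_j$. Since $4+8e^2+64<128$, convexity and superadditivity give (1). ∎

## 4. Proof of Theorem 5

The lower bound is immediate. For the upper bound, scale so that $U$ and $T$ have radius $1$, and write $w=w_A(U,T)$.

**Reduction to bounded symmetric entries.** Replacing $A$ by $A-A'$, we may assume symmetry. Let $K=2\mathbb E\max|A_{ij}|$. All entries are bounded by $K$ with probability at least $1/2$. The events "$A_{ij}$ is the only entry exceeding $K$ in modulus" are disjoint, so independence gives
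$$\tfrac12\sum_{i,j}\mathbb E|A_{ij}|\mathbf 1\{|A_{ij}|>K\}\le\mathbb E\max|A_{ij}|.$$
The large entries therefore contribute at most $K$. Deleting them does not increase $w$, by (F1) conditionally on the magnitudes. After rescaling, the entries are copies of a symmetric $\xi$ with $|\xi|\le1$. We must prove the bound $C(w+\log N)$.

**Reduction to one class.** Round all coordinates toward zero to $\eta\mathbb Z$. Since $\|A\|_{\rm op}\le N$, this changes each $\langle u,Ax\rangle$ by at most $2$.

Let $\ell=\lceil2\log N\rceil$. The *head* of a vector consists of its $\ell$ largest coordinates in modulus, or all of them if there are fewer. Classify vectors by the positions and values of the head and the multiset of the remaining levels. There are at most $\exp(C\log^2N)$ classes. By (F2), at an additive cost $C\log N$ it suffices to treat one class $U_0\subset U$ and one class $T_0\subset T$.

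Choose $u^0\in U_0$ and $x^0\in T_0$, with head positions $I$ and $J$. By symmetry of $A$, the expected maximum of $|\langle u,Ax\rangle|$ is at most $1$ plus twice that of $\langle u,Ax\rangle$. On $U_0\times T_0$,
$$\langle u,Ax\rangle=\langle u^0_I,Ax\rangle+\langle u_{I^c},Ax^0_J\rangle+\langle u_{I^c},Ax_{J^c}\rangle.$$
The first two terms have expected maximum at most $w$, by (F1).

For the third, take $A_{ij}$ to be the first member of the sequence defining $(P_1)_{ij}$. Then $\mathbb E[P_1\mid A]=(1-1/e)A$. Apply Jensen's inequality and Proposition 7 on $I^c\times J^c$, with $a_i=\lambda(u_i^0)$ and $b_j=\lambda(x_j^0)$. Rows and columns play the same role, so it remains to show
$$\mathbb E\max_{x\in T_0}\langle a,P_1x_{J^c}\rangle\lesssim w+1.\tag{6}$$

**Removing the Poissonization.** Order the rows so that $|u_i^0|$ is nonincreasing and $I=\{1,\dots,\ell\}$. Let $\nu_{ij}$ be the Poisson counts, and consider the event
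$$\mathcal E=\Big\{\sum_{\ell<i\le k}\nu_{ij}\le4k\ \text{ for all }k>\ell\text{ and all }j\Big\}.$$
A Poisson$(k)$ variable exceeds $4k$ with probability at most $e^{-2k}$. Thus $\mathbb P(\mathcal E^c)\le N^{-3}$. Since $\mathbb E\|P_1^{\mathsf T}a\|^2\le4n$, the event $\mathcal E^c$ contributes $O(1)$ to (6) by Cauchy–Schwarz.

Condition on counts in $\mathcal E$, and list the summands of each column in order of their rows. There are at most $4m$ of them, and the $l$-th lies in a row $i\ge\lceil l/4\rceil$. Its coefficient $a_i$ is thus at most $2|u^0_{\lceil l/4\rceil}|$. Apply (F1) and split the summands according to $l$ modulo $4$. The conditional expectation is at most $8\,\mathbb E\max_{x\in T_0}\langle u^0,Ax\rangle\le8w$. This proves (6). ∎

## 5. Sparse matrices

### Proof of Theorem 1

Let $A,A'$ be independent matrices from model (a), and put $\Delta=\kappa+(\log N+\sqrt q)/\sqrt s$.

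**Reduction to model (a).** For each column, choose a uniform ordering of the rows, random signs, and an independent $M_j\sim\operatorname{Bin}(m,s/m)$. Keeping the first $s$ positions gives $\Phi$ in model (b). Keeping the first $M_j$ gives $A$. Under this coupling $\mathbb E[A\mid\Phi]=\theta\Phi$, where
$$\theta=\frac{\mathbb E\min(M_j,s)}s=1-\frac{\mathbb E|M_j-s|}{2s}\ge\frac12.$$
For model (c), use the same coupling inside each block, with $(m/s,1)$ in place of $(m,s)$. By (F3) and Jensen's inequality, in all three models
$$\Big\|\sup_T\Big|\sum_{i\ne j}x_ix_j\langle\Phi_i,\Phi_j\rangle\Big|\Big\|_{L_q}\le16\|Z\|_{L_q},\qquad Z=\sup_{x,y\in T}|\langle Ay,A'x\rangle|.$$

**Two applications of Theorem 5.** Let $R=\sup_T\|Ax\|$. Theorem 5 with $U$ the unit ball, followed by (F2), gives $\|R\|_{L_q}\lesssim1+\Delta$.

Now condition on $A$, and apply Theorem 5 and (F2) to $A'$ with $U=AT$. This gives
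$$\|Z\|_{L_q(A')}\lesssim R\Delta+\sup_{x\in T}f_x(A),\qquad f_x(A)=\mathbb E_{A'}h(A^{\mathsf T}A'x).\tag{7}$$

For $\|x\|\le1$, round each $\max(|x_j|,n^{-1/2})$ up to a power of two and sort the coordinates. The resulting vectors form a set $\mathcal N_n$ of size at most $\exp(C\log^2N)$, and each has norm at most $3$. By exchangeability of the columns of $A'$ and (F1),
$$\sup_{x\in T}f_x\le\max_{b\in\mathcal N_n}f_b.$$
Each $f_b$ is convex and $3$-Lipschitz in the entries of $A$. By Fubini, $\mathbb Ef_b\le\kappa\,\mathbb E\|A'b\|\le3\kappa$. Hence (F2) gives $\|\sup_Tf_x\|_{L_q}\lesssim\Delta$, and (7) yields $\|Z\|_{L_q}\lesssim\Delta+\Delta^2$.

**Conclusion.** The columns have norm $1$ in models (b) and (c). In model (a), Bernstein's inequality gives $\big\|\max_j|\|A_j\|^2-1|\big\|_{L_q}\lesssim\Delta+\Delta^2$. Therefore
$$\Big\|\sup_T\big|\|\Phi x\|^2-1\big|\Big\|_{L_q}\lesssim\Delta+\Delta^2.$$
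Finish with $|t-1|\le\min(|t^2-1|,|t^2-1|^{1/2})$, valid for $t\ge0$. ∎

### Proof of Theorem 2

**The case $r=1$.** Fix $\|u\|\le1$. Then $h(\Phi^{\mathsf T}u)\le L$ with probability at least $1/2$. This quantity is a convex $1$-Lipschitz function of independent variables bounded by $1$: the entries in model (a), and the numbers $\langle\Phi_j,u\rangle$ in model (b). By (F2), $\mathbb Eh(\Phi^{\mathsf T}u)\lesssim L$. In model (a) this says that $\kappa_{m,s}\lesssim L$.

For model (b), construct $A$ from orderings and counts $M_j$ as above. Condition on counts with $\max M_j\le8s$, and divide each ordering into consecutive batches of $s$ positions. This writes $A$ as a sum of eight matrices, each distributed as a conditional expectation of a copy of $\Phi$. The complementary event has probability at most $ne^{-8s}$ and contributes $O(1)$ by Cauchy–Schwarz. Again $\kappa_{m,s}\lesssim L$.

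**General $r$.** Model (a) with parameters $(rm,rs)$ is $r^{-1/2}\tilde A$, where $\tilde A$ has $rm$ rows distributed like those of $A$. Fix $u$ in the unit ball of $\mathbb R^{rm}$. Its $m$ largest coordinates contribute at most $\kappa_{m,s}$ to $\mathbb Eh(\tilde A^{\mathsf T}u)$. The remainder $v$ satisfies $\|v\|_\infty\le m^{-1/2}$.

Put $Y=\sqrt m\,\tilde A^{\mathsf T}v$ and $Y'=A^{\mathsf T}(1,\dots,1)$. Then
$$\mathbb P(|Y_j|>t)\le2e^{-t^2/4}\quad(0\le t\le3\sqrt s),\qquad\mathbb P(|Y'_j|\ge t)\ge ce^{-Ct^2}\quad(0\le t\le\sqrt s).$$
The first bound is Bernstein's inequality. For the second, a column has at least $s$ nonzero entries with probability at least $1/2$. Apply the usual binomial lower bound to the first $s$ signs, and symmetry to the rest.

By (F5), the coordinates of $Y$ of modulus at most $3\sqrt s$ contribute at most $C\,\mathbb Eh(Y')\le C\sqrt m\,\kappa_{m,s}$ to $\mathbb Eh(Y)$. Since $\mathbb EY_j^4\le4$, the other coordinates have expected squared norm $O(ne^{-9s/8})=O(1)$. Thus $\kappa_{rm,rs}\lesssim(\kappa_{m,s}+1)/\sqrt r$. The last assertion follows from Theorem 1. ∎

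## 6. Applications

**Proof of Corollary 3.** By Theorem 1 it suffices to bound $\mathbb Eh(Y)$, where $Y=A^{\mathsf T}u$ and $\|u\|\le1$. The coordinates of $Y$ are i.i.d. and symmetric, with variance at most $1/m$.

(i) Let $F_l$ be the norm of the projection of $Y$ onto the $l$-th subspace. Then $\mathbb EF_l\le\sqrt{d/m}$, and (F2) gives $\kappa\lesssim\sqrt{d/m}+\sqrt{(1+\log M)/s}$.

Also, $F_l$ is a supremum of sums of independent centered terms bounded by $\alpha/\sqrt s$, and each sum has variance at most $1/m$. Talagrand's inequality for such suprema [KR] gives
$$\|F_l\|_{L_q}\lesssim\mathbb EF_l+\sqrt{q/m}+q\alpha/\sqrt s.$$
Take $q=1+\log M$.

(ii) Here $h(Y)$ is at most twice the norm of the $k$ largest coordinates of $\Psi^{\mathsf T}Y$. For $q\ge2$, Hölder's and Bernstein's inequalities give
$$\mathbb Eh(Y)\lesssim\sqrt k\,(n/k)^{1/q}\big(\sqrt{q/m}+q\mu/\sqrt{ns}\big).$$
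The choice $q=2\log(en/k)$ yields $\kappa\lesssim\sqrt{k\log(en/k)/m}+\mu/\sqrt s$.

(iii) Viewing $Y$ as a matrix, $h(Y)\le\sqrt r\|Y\|_{\rm op}$. By Seginer's theorem [Se], the expected operator norm of a matrix with i.i.d. centered entries is at most a constant times the expected largest row or column norm. By (F2), $\kappa\lesssim\sqrt{rd/m}+\sqrt{r\log(2d)/s}$. ∎

**Proof of Corollary 4.** For $z\in\mathbb R^n$, let $\tau(z)$ be the $\psi_2$ norm of a uniformly chosen coordinate. Randomly permuted numbers are negatively associated [JP], so
$$\mathbb Ee^{\langle\theta,\Sigma\Pi^{\mathsf T}z\rangle}=\mathbb E\prod_j\cosh(\theta_j|z_{\pi(j)}|)\le\prod_j\mathbb E\cosh(\theta_j|z_{\pi(j)}|)\le e^{C\tau(z)^2\|\theta\|^2}.$$
By (F4), $\|h(\Sigma\Pi^{\mathsf T}z)\|_{L_q}\lesssim\tau(z)(\gamma(T)+\sqrt q)$.

Take $z=\mathsf H^{\mathsf T}Y$ with $Y=A^{\mathsf T}u$. Given $(|Y_j|)_j$, each $z_l$ is a Rademacher sum of variance $v^2=\|Y\|^2/n$. If $v>0$, then $\Lambda=n^{-1}\sum_le^{z_l^2/4v^2}$ has conditional mean at most $2$. Jensen's inequality gives $\tau(z)^2\lesssim v^2(1+\log\Lambda)$. Hence $\mathbb E\tau(z)\lesssim\|u\|/\sqrt m$.

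It follows that $F_u=\mathbb E_Ah(\Sigma\Pi^{\mathsf T}\mathsf H^{\mathsf T}A^{\mathsf T}u)$ satisfies $\|F_u\|_{L_q}\lesssim\|u\|(\gamma(T)+\sqrt q)/\sqrt m$. As in Section 5, $\kappa(\mathsf H\Pi\Sigma T)\le\max_{u\in\mathcal N_m}F_u$. Taking $q=1+\log^2N$ gives
$$\mathbb E\,\kappa(\mathsf H\Pi\Sigma T)\lesssim(\gamma(T)+\log N)/\sqrt m.$$
Apply Theorem 1 conditionally on $\Pi$ and $\Sigma$. ∎

## 7. Proof of Theorem 6

We would like to condition on the column norms and chain through points at which $\|Dx\|$ is small. Conditioning can destroy both centering and the subgaussian bound. We restore them by subtracting a short vector from each column, and then control the total effect of these corrections.

### Two lemmas

For families $z=(z_j)_{j\le n}$ and $z'$ of vectors in $\mathbb R^m$, write
$$Q(z,z')=\sum_{i\ne j}\langle z_i,z_j'\rangle,\qquad|z|^2=\sum_j\|z_j\|^2,\qquad\|z\|_*^2=\Big\|\sum_jz_j\Big\|^2+|z|^2,$$
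and $Q(z)=Q(z,z)$. Then $|Q(z,z')|\le\|z\|_*\|z'\|_*$ and $\|z\|_*^2=Q(z)+2|z|^2$. For a matrix $M$, write $M[x]=(x_jM_j)_j$. Thus $Q(A[x])=\|Ax\|^2-\|Dx\|^2$.

**Lemma 8.** Suppose the pairs $(z_j,z'_j)$ are independent, each $z_j$ is centered, and $\sum_j\|z_j\|_{\psi_2}^2\le a^2$. Then $Q(z,z')/\|z'\|_*$ has $\psi_2$ norm $O(a)$, with the convention $0/0=0$. In particular, $\|z\|_*\le2|z|+\zeta$ with $\|\zeta\|_{\psi_2}\lesssim a$.

*Proof.* For a uniform subset $J\subset\{1,\dots,n\}$, let $S_J=\sum_{j\in J}z_j$ and $S'_J=\sum_{j\notin J}z'_j$. Then
$$Q(z,z')=4\,\mathbb E_J\langle S_J,S'_J\rangle,\qquad\|z'\|_*^2=4\,\mathbb E_J\|S'_J\|^2.$$
For fixed $J$, independence shows that $\zeta_J=\langle S_J,S_J'\rangle/\|S_J'\|$ has $\psi_2$ norm $O(a)$. Cauchy–Schwarz gives $|Q(z,z')|\le2(\mathbb E_J\zeta_J^2)^{1/2}\|z'\|_*$, and Jensen's inequality gives the first claim. For the second, take $z'=z$. ∎

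**Lemma 9.** Let $X$ be a centered random vector with $\|X\|_{\psi_2}\le1$. Let $E\in\sigma(X)$ have probability $p>0$. There is a function $V$ of $X$ such that, conditionally on $E$, the vector $X-V$ is centered with $\psi_2$ norm $O(1)$, and
$$\mathbb E[e^{c\|V\|^2}\mid E]\le p^{-1/2}.$$

*Proof.* By van Handel's subgaussian comparison theorem [vH, Corollary 1.2], we can write $X=C_0\mathbb E[G\mid X]$, with $G$ standard Gaussian and $C_0$ absolute. Given $E$, the law of $G$ has a density $f\le1/p$ with respect to Gaussian measure.

We use Föllmer's construction (see [Le]). Under Wiener measure weighted by $f(W_1)$, there are a Brownian motion $W'$ and an adapted drift $v$ such that
$$W_1=W_1'+\int_0^1v_t\,dt,\qquad\log f(W_1)=\int_0^1\langle v_t,dW'_t\rangle+\frac I2,\qquad I=\int_0^1\|v_t\|^2dt.$$
The exponential supermartingale gives
$$1\ge\mathbb E\exp\Big(-\frac12\int_0^1\langle v_t,dW'_t\rangle-\frac I8\Big)=\mathbb E\big[f(W_1)^{-1/2}e^{I/8}\big]\ge p^{1/2}\,\mathbb Ee^{\|W_1-W_1'\|^2/8}.$$
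So, under $\mathbb P(\cdot\mid E)$, we can couple $(X,G)$ with a standard Gaussian $G'$ such that $\mathbb Ee^{\|G-G'\|^2/8}\le p^{-1/2}$. Under this measure put $V=C_0\mathbb E[G-G'\mid X]$. Then $X-V=C_0\mathbb E[G'\mid X]$. Both claims follow from Jensen's inequality. ∎

### The decomposition

By approximation and scaling, assume that $T$ is finite and $K=\operatorname{rad}(T)=1$. Then $\gamma=\gamma(T)\gtrsim1$. Let $\ell_j$ be the least nonnegative integer with $\|A_j\|\le2^{\ell_j}$, and put
$$\rho(x)=\Big(\sum_j4^{\ell_j}x_j^2\Big)^{1/2}\le1+2\|Dx\|\qquad(x\in T).$$

For $k=0,1,\dots,\infty$, let $\mathcal F_k$ be generated by the variables $\min(\ell_j,2k)$. Apply Lemma 9 to $A_j$ on each event $\{\ell_j=i\}$ and $\{\ell_j\ge2k\}$ of positive probability. Let $V_j^k$ be the correction for $\{\ell_j=i\}$ when $\ell_j=i<2k$, and the correction for $\{\ell_j\ge2k\}$ otherwise. Put $B^k=A-V^k$ and $B=B^\infty$. The columns $V_j^k$ and $B_j^k$ are functions of $A_j$, and they have the following properties.

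- **(P1)** Given $\mathcal F_r$ with $r\le k$, the columns of $B^k$ are independent and centered, with $\psi_2$ norm $O(1)$. Unconditionally, the same holds for $V^k=A-B^k$.
- **(P2)** $V_j^k=V_j^\infty$ whenever $\ell_j<2k$.
- **(P3)** $\mathbb Ee^{c\|V_j^k\|^2}\le2k+1$ for finite $k$, and $\mathbb Ee^{c\|V_j^\infty\|^2-\ell_j}\le2$.

Take the partitions from (F4). Their cells are eventually singletons. Put $e_k(x)=\operatorname{diam}\mathcal A_k(x)+2^{-k}$ and $e_{-1}=1$, so that
$$\sum_{k\ge0}2^{k/2}e_{k-1}(x)\lesssim\gamma.$$

Fix $t\ge1$. Below, "with high probability" means with probability at least $1-Ce^{-t^2}$. We repeatedly use the following union bound. If for each $k$ we have $O(2^{2^k})$ variables of $\psi_2$ norm $O(1)$, then with high probability those at step $k$ are $O(t2^{k/2})$, simultaneously for all $k$.

### Step 1: the main part

Condition on $\mathcal F_\infty$. In each cell choose a point minimizing $\rho$. Let $\pi_k=\pi_k(x)$ be the point chosen in $\mathcal A_k(x)$, and let $\pi_{-1}=0$. Then $\rho(\pi_k)\le\rho(x)$ and
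$$Q(B[x])=\sum_{k\ge0}Q\big(B[\pi_k-\pi_{k-1}],\,B[\pi_k+\pi_{k-1}]\big).$$
Let $R(x)=\max\{\|B[y]\|_*:y\in T,\ \rho(y)\le\rho(x)\}$. By (P1), Lemma 8 and the union bound, with high probability
$$|Q(B[x])|\lesssim t\gamma R(x)\qquad\text{for all }x\in T.$$

By (P3), $\|B_j\|\lesssim2^{\ell_j}+\zeta_j$, where $\zeta_j=(\|V_j^\infty\|^2-\ell_j/c)_+^{1/2}$ has unconditional $\psi_2$ norm $O(1)$. The process $y\mapsto(\sum_j\zeta_j^2y_j^2)^{1/2}$ has subgaussian increments, by the triangle and Jensen inequalities. So (F4) gives $|B[y]|\lesssim\rho(y)+t\gamma$ on $T$ with high probability.

Apply both bounds at a point attaining $R(x)$. This gives $R(x)^2\lesssim t\gamma R(x)+\rho(x)^2+t^2\gamma^2$, and therefore
$$|Q(B[x])|\lesssim t\gamma\,(\rho(x)+t\gamma).\tag{8}$$

### Step 2: the corrections

Now choose a deterministic point in each cell, and let $x^{(k)}$ be the one in $\mathcal A_k(x)$. Put $v_k=V^k[x^{(k)}]$. For $k\ge1$ we have $v_k-v_{k-1}=z_k+z_k'$, where
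$$z_k=V^k[x^{(k)}-x^{(k-1)}],\qquad z'_k=(V^k-V^{k-1})[x^{(k-1)}].$$
Let $J_k=\{j:\ell_j\ge2k-2\}$. We claim that with high probability, for all $x$ and $k$,
$$\|v_k\|_*\lesssim t2^{k/2},\qquad\|z_k\|_*\lesssim t2^{k/2}e_{k-1}(x),\qquad\|z_k'\|_*\lesssim t2^{k/2}\big(\|x^{(k-1)}_{J_k}\|+2^{-k}\big).\tag{9}$$

For deterministic $y$ and $r\le k$, (P3) and Markov's inequality give
$$\sum_jy_j^2\|V_j^r\|^2\,\mathbf 1\{\|V_j^r\|>Ct2^{k/2}\}\le4^{-k}\|y\|^2$$
outside an event of probability $\exp(-2t^22^k)$. Only $O(2^{2^k})$ pairs $(y,r)$ are needed at step $k$. Also, $z_k'$ is supported on $J_k$ by (P2). This proves (9) with $|\cdot|$ in place of $\|\cdot\|_*$.

Lemma 8 upgrades these bounds to $\|\cdot\|_*$. For $v_k$ and $z_k$, apply it unconditionally. For $z_k'$, apply it given $\mathcal F_{k-1}$. Under this conditioning $J_k$ is fixed, and $V^k-V^{k-1}=B^{k-1}-B^k$ has independent centered columns of $\psi_2$ norm $O(1)$. This proves (9).

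Given $x$, let $k_0$ be the least integer with $2^{k_0}\ge1+\rho(x)$. For $k>k_0$ we have $\|x_{J_k}\|\le4^{1-k}\rho(x)\le2^{1-k}$, and so $\|x^{(k-1)}_{J_k}\|\le e_{k-1}(x)$. For large $k$, $v_k=V^\infty[x]$. Summing the increments over $k>k_0$ gives
$$A[x]=B[x]+v_{k_0}+\omega,\qquad\|\omega\|_*\lesssim t\gamma.\tag{10}$$

### Step 3: conclusion

For each $k$ and each cell, the linear process $y\mapsto Q(B[y],v_k)/\|v_k\|_*$ has subgaussian increments by Lemma 8. By (F4) and a union bound, with high probability it is $O(\gamma+t2^{k/2})$ on $T$, for all $k$ and all cells. Together with (9) and $2^{k_0}\le2(1+\rho(x))$, this gives
$$|Q(B[x],v_{k_0})|+|Q(v_{k_0})|\lesssim t^2\gamma\,(1+\rho(x)).\tag{11}$$

By (10),
$$Q(A[x])=Q(B[x]+v_{k_0})+2Q(A[x],\omega)-Q(\omega).$$
Put $\Gamma=t^2\gamma$. Combining (8), (10) and (11), with high probability every $x\in T$ satisfies
$$\big|\|Ax\|^2-\|Dx\|^2\big|\lesssim\Gamma\big(\|Ax\|+\|Dx\|+\Gamma\big).$$
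If $\|Ax\|+\|Dx\|\ge\Gamma$, dividing by this sum gives $\big|\|Ax\|-\|Dx\|\big|\lesssim\Gamma$. Otherwise the same bound is trivial. Thus the supremum exceeds $Ct^2\gamma$ with probability at most $Ce^{-t^2}$. Integrating over $t$ proves the theorem. ∎
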